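\documentclass[11pt]{article}

\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\Sp}{\mathbf S}
\newcommand{\1}{\mathbf 1}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\hU}{\widehat U}
\newcommand{\tU}{\widetilde U}

\title{Spin-wave magnetization and nearly exponential susceptibility\\
of the two-dimensional quantum Heisenberg ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
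\maketitle

\begin{abstract}
We prove the logarithmic spin-wave law for the magnetization of the
nearest-neighbour quantum Heisenberg ferromagnet on \(\Z^2\), with its exact
coefficient and at every fixed spin, for fields as small as
\(\exp(-c\beta/\log\beta)\). We also show that the zero-field susceptibility
is at least \(\exp(c\beta/\log\beta)\). Up to the factor \(\log\beta\) in the
exponent, this is the exponential growth predicted by Takahashi. The known
free-energy asymptotics resolve only fields that are polynomially small in
\(\beta\).
\end{abstract}

\section{Introduction}
\label{sec:introduction}

A planar isotropic ferromagnet has no spontaneous magnetization at positive
temperature \cite{MerminWagner}. It is nevertheless expected to stay aligned
over enormous distances. In a field \(h\), spin-wave theory gives a magnon
density of about \(\log(1/\beta h)/(4\pi S\beta)\), where \(S\) is the spin and
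\(\beta\) the inverse temperature. This density reaches \(S\) only when \(h\) is
exponentially small in \(\beta\). Takahashi \cite{Takahashi1986,Takahashi1987}
accordingly predicted a susceptibility of order \(e^{4\pi S^2\beta}\) and a
correlation length of order \(e^{2\pi S^2\beta}\), up to powers of \(\beta\).
Schwinger bosons \cite{ArovasAuerbach} and the renormalization group
\cite{KopietzChakravarty} lead to the same exponents.

For classical spins, an exponential lower bound on the susceptibility follows
from the infrared bound \cite{FSS}, and the correlation length is now known to
be finite \cite{OpenAIOn,DingHuangYang}. The quantum ferromagnet is not
reflection positive \cite{Speer}, and its rigorous theory has proceeded through
the free energy. The leading term was found by Correggi, Giuliani and Seiringer
in three dimensions \cite{CGS}. In two dimensions, the upper bound is due to
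Napi\'orkowski and Seiringer \cite{NS} and the lower bound to Klippel
\cite{KlippelNN}, who then treated general exchange kernels and fields on the
scale \(1/\beta\) \cite{KlippelLR}. These estimates have errors of polynomial
size. They give no information on the response to smaller fields.

In dimension \(d\geq3\), spontaneous magnetization was recently proved by a
pinning argument in the loop representation \cite{OpenAIOrder}. The same method
gives Bloch's law \cite{OpenAIBloch} and infinite cycles in the interchange
process \cite{KlippelCycles}. It depends on transience of the random walk. In
two dimensions we know of no earlier lower bound on the susceptibility that
grows faster than a power of \(\beta\).

We show that spin-wave theory gives the correct magnetization almost down to the
exponential scale. Fix \(S\in\{\frac12,1,\frac32,\ldots\}\). On the torus
\(\T_L=(\Z/L\Z)^2\), let
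\begin{equation}
 H_{L,h}:=\sum_{\langle x,y\rangle}\bigl(S^2-\Sp_x\cdot\Sp_y\bigr)
 +h\sum_x\bigl(S-S_x^3\bigr),
 \label{eq:hamiltonian}
\end{equation}
where the first sum runs over unordered nearest-neighbour pairs. The free energy
and, for \(h>0\), the magnetization are
\begin{equation}
 f(\beta,h):=-\lim_{L\to\infty}\frac1{\beta L^2}\log\Tr e^{-\beta H_{L,h}},
 \qquad m(\beta,h):=S-\partial_hf(\beta,h).
 \label{eq:free-energy}
\end{equation}
The derivative exists by the Lee--Yang theorem \cite{Asano,SuzukiFisher}.

\begin{theorem}[Spin-wave magnetization law]
\label{thm:main}
For every \(S\) there is \(c_S>0\) such that, as \(\beta\to\infty\),
\begin{equation}
 S-m(\beta,h)=\bigl(1+o(1)\bigr)\frac{\log(1/h)}{4\pi S\beta},
 \label{eq:main}
\end{equation}
uniformly in
\begin{equation}
 (\log\beta)^5\leq\log\frac1h\leq\frac{c_S\beta}{\log\beta}.
 \label{eq:range}
\end{equation}
\end{theorem}

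In particular, a field of size \(\exp(-c_S\beta/\log\beta)\) polarizes the system
almost completely. Theorem~\ref{thm:susceptibility} states the consequence at
zero field. The upper limit in \eqref{eq:range} falls short of the predicted one
by a factor of order \(\log\beta\). We do not obtain the constant \(4\pi S^2\),
and we prove no upper bound on the susceptibility.

\subsection{Proof description}
\label{subsec:description}

We work in T\'oth's loop representation \cite{Toth} and start from the framework
of \cite{OpenAIOrder}. Some space-time points are pinned in the up direction.
Loops that miss the pins, which we call loose, carry all reversed spins. Given
the loose loops, the other loops are described on average by a random walk that
avoids them. Negative dependence bounds the probability that \(k\) given points
are loose by \((2q)^k\), where \(q\) is a return probability of this walk after
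the \(k\) points have also been pinned. One can therefore argue by downward
induction on the pin set. These steps, and the splitting behind
\eqref{eq:energy-split}, are due to \cite{OpenAIOrder}.

We place pins on a lattice of spacing \(R\approx h^{-1/2}\). A free walk then has
return probability of order \(p\asymp\log R/\beta\), and one expects \(k\) points
to be loose with probability at most \((kp)^k\). This is useless for \(k>1/p\).
In dimension three, far-apart points are almost independent, and a Peierls
argument excludes large obstacles. In the plane they are not, because the Green
function is logarithmic. Obstacles of small density could then form long walls
and confine the walk. Excluding this is the main task.

To do so we carry a second estimate through the induction. It states that the
mean number of lines running from one cloud of pins towards a neighbouring cloud
is at least \(c\beta\), at every scale. Negative dependence makes a much smaller
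flux exponentially unlikely. Moreover, pinning points whose loops already meet a
pin changes neither the weight nor the loose loops. The exponential bound thus
passes to the original measure at no cost (Lemma~\ref{lem:comparison}). We pin
whole boxes of \(s\) points at a time. A cloud then has only \(e^{C\beta/s}\)
subsets, and for large \(s\) a union bound controls all cuts, as for a random
expander. The outcome is a Poincar\'e inequality at each scale that requires no
information on the shape of the obstacles (Lemma~\ref{lem:poincare}).

That inequality loses a power of \(\beta\), and the loss must not accumulate over
scales. We use it only to interpolate across the exceptional regions. Elsewhere
we use the microscopic Dirichlet form, with its exact constant
(Proposition~\ref{prop:pairing}). The exceptional regions must therefore have
density below a large negative power of \(\beta\). This requires \(k\) of order
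\(\log\beta\) in the bound \((kp)^k\), hence \(p\leq c/\log\beta\). It is the
source of the logarithm in \eqref{eq:range}.

\section{Model and further results}
\label{sec:results}

We now state the zero-field consequences. Write \(\langle\,\cdot\,\rangle_{L,h}\)
for the Gibbs state of \eqref{eq:hamiltonian}. Define the susceptibility and the
field needed for half saturation by
\begin{equation}
 \chi(\beta):=\liminf_{L\to\infty}\frac\beta{L^2}
 \Bigl\langle\Bigl(\sum_xS_x^3\Bigr)^2\Bigr\rangle_{L,0},
 \qquad
 h_*(\beta):=\inf\{h>0:m(\beta,h)\geq S/2\}.
\end{equation}

\begin{theorem}[Susceptibility and crossover field]
\label{thm:susceptibility}
For all sufficiently large \(\beta\),
\begin{gather}
 \chi(\beta)\geq S\exp\Bigl(\frac{c_S\beta}{\log\beta}\Bigr),
 \label{eq:chi}\\
 \frac{c_S\beta}{\log\beta}\leq\log\frac1{h_*(\beta)}
 \leq\bigl(8\pi S^2+o(1)\bigr)\beta.
 \label{eq:crossover}
\end{gather}
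\end{theorem}

The upper bound in \eqref{eq:crossover} is the Mermin--Wagner argument. Together,
the two bounds give \(\log(1/h_*)=\beta^{1+o(1)}\). The estimate \eqref{eq:chi}
also bounds the correlation length from below. If
\(\langle S_x^3S_y^3\rangle_{L,0}\leq S^2e^{-|x-y|/\xi}\) on all large tori, then
\(\chi\leq C\beta S^2(1+\xi)^2\), so that \(\xi\geq\exp(c_S\beta/(3\log\beta))\)
for large \(\beta\).

Below, \(r:=2S\). Constants \(C,c>0\) may depend on \(S\) and on an integer \(b\)
chosen in Section~\ref{sec:poincare}. A constant is called absolute if it depends
on neither. Every \(o(\cdot)\) refers to \(\beta\to\infty\) and is uniform in all
parameters other than \(S\) and \(b\).

\section{Loops, pins and flux}
\label{sec:loops}

This section collects the tools from \cite{OpenAIOrder} and derives from them the
lower-tail bound for the flux in Lemma~\ref{lem:comparison}(b).

Replace each site by \(r\) \emph{slots}, and join two slots by an edge when their
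sites are neighbours. On every edge, place a Poisson process of \emph{links} with
rate \(1/2\) on the circle \(\R/\beta\Z\). A link exchanges the lines at its two
ends. Fix an integer \(N\) and put \(\kappa=\beta/N\). At time \(-\kappa/2\),
apply an independent uniform permutation of the slots at each site. The lines
close into loops \(\gamma\), and \(|\gamma|\) is the number of slots of \(\gamma\)
at time zero. With \(\EE\) denoting expectation for this process
\cite{Toth,Nachtergaele},
\begin{equation}
 \Tr e^{-\beta H_{L,h}}=\EE\prod_\gamma\bigl(1+e^{-\beta h|\gamma|}\bigr).
 \label{eq:toth}
\end{equation}

A \emph{grid point} is a slot at a time in \(\kappa\Z/\beta\Z\). Let \(D\) be a
nonempty set of grid points, called \emph{pins}. A loop, and every point on it, is
\emph{anchored} if the loop meets \(D\) and \emph{loose} otherwise. Let \(n_D\) be
the number of loose loops and \(Z_D:=\EE2^{n_D}\). Let \(\PP_D\) be the law with
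density \(2^{n_D}/Z_D\). The permutation \(\sigma\) of \(D\) sends each pin to the
next pin on its loop.

The \emph{environment} \(\eta\) is the collection of loose trajectories. Given
\(\eta\), the \emph{walk} moves on the anchored slots as follows. It crosses each
edge between anchored slots at rate \(1/2\). When a loose line jumps onto its slot,
it moves to the vacated slot. At time \(-\kappa/2\) it moves to a uniformly chosen
anchored slot of its site. It uses new randomness in each period. Its transition
matrices are doubly stochastic, and their transposes define the backward walk. For
\(y,y'\in D\), let \(Q_D(y,y')\) be the probability that \(y'\) is the first pin
met by the walk after leaving \(y\).

Recall that a polynomial is stable if it has no zero with all variables in the open
upper half-plane. The next lemma is contained in \cite[Sections~2--4]{OpenAIOrder}.
We recall its proof.

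\begin{lemma}
\label{lem:tools}
\begin{enumerate}[label=(\alph*)]
\item \(\PP_D(\sigma(y)=y'\mid\eta)=Q_D(y,y')\) for all \(y,y'\in D\).
\item For \(A\subset D\), the polynomial \(\EE_D\prod_{y\in\sigma(A)}w_y\) is
stable. In particular,
\(\PP_D(\sigma(A)=A)\leq\prod_{y\in A}\PP_D(y\in\sigma(A))\), and
\(|\sigma(A)\setminus A|\) has the law of a sum of independent Bernoulli variables.
\item Under \(\PP_D\), the factorial moment measures of the links are bounded by
those of a Poisson process of rate one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Given \(\eta\), the other lines form the interchange process on the anchored
slots, conditioned on the event \(E\) that all its loops meet \(D\). Let \(\Pi\) be
the permutation matrix of the unconditioned process that takes each anchored grid
point to the next grid time. Its mean is the transition matrix of the walk. The
matrix \(\Pi\) is a limit in law of products of deterministic permutations and
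independent Bernoulli transpositions. A transposition differs from the identity by
rank one, so
\[
 \EE\det(X+Y\Pi Y')=\det\bigl(X+Y(\EE\Pi)Y'\bigr)
\]
for deterministic matrices \(X,Y,Y'\). If \(B\) is the set of anchored grid points
outside \(D\), then
\[
 \det(I-\Pi_{BB})=\1_E,\qquad
 \det\begin{pmatrix}I-\Pi_{BB}&-\Pi_{By'}\\ \Pi_{yB}&\Pi_{yy'}\end{pmatrix}
 =\1_E\1_{\{\sigma(y)=y'\}}.
\]
Take expectations and divide. The quotient is the Schur complement that equals
\(Q_D(y,y')\).

(b) Let \(\pi\) take each grid point along its line to the next grid time. The
polynomial \(\EE\prod_x(v_x+w_{\pi(x)})\) is stable, since partial symmetrization
preserves stability of multiaffine polynomials \cite{BBL}. For \(x\notin D\), put
\(v_x=w_x=t\) and take the coefficient of \(t\). This preserves stability. It removes
\(x\) from its cycle, and produces a factor \(2\) when \(x\) is a fixed point.
Removing all such \(x\) leaves \(Z_D\EE_D\prod_{y\in D}(v_y+w_{\sigma(y)})\). Now
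differentiate in \(v_y\) for \(y\notin A\) and set \(v=0\). The product bound is the
negative dependence proved in \cite{BBL}. Setting \(w_y=1\) on \(A\) and \(w_y=t\)
elsewhere gives a polynomial with only real zeros, which proves the last claim.

(c) Inserting a link raises \(n_D\) by at most one. Apply the Mecke formula.
\end{proof}

For \(A\subset D\), let \(u=u_A\) be the function on anchored space-time points that
gives the probability that the next pin met by the walk lies in \(A\). Write
\(u_\tau\) for its restriction to time \(\tau\) and \(u^-\) for its left limit in time.
Thus \(u^-=\1_A\) on \(D\). The \emph{flux} out of \(A\) is
\begin{equation}
 \Phi=\Phi_D(A):=\sum_{y\in A,\ y'\in D\setminus A}Q_D(y,y')
 =\EE_D\bigl[\,|\sigma(A)\setminus A|\bigm|\eta\,\bigr].
\end{equation}
Since \(Q_D\) is doubly stochastic, \(\sum_Du=|A|\) and
\begin{equation}
 \sum_{y\in D}|u^-(y)-u(y)|=2\Phi.
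 \label{eq:jumps}
\end{equation}

Let \(\|\nabla u_\tau\|^2\) be the sum of squared differences over edges between
anchored slots. Between pins, forced moves and site permutations,
\(\partial_\tau\|u_\tau\|^2=\|\nabla u_\tau\|^2\). Forced moves preserve
\(\|u_\tau\|\), and the site permutations can only increase it. Therefore
\(\int_0^\beta\|\nabla u_\tau\|^2d\tau\leq\sum_Du(1-u)\leq2\Phi\). For an open time
interval \(I\), or the whole circle, we get
\begin{equation}
 \cE(I):=\int_I\|\nabla u_\tau\|^2\,d\tau
 +\sum_{\substack{y\in D\\ \text{at a time in }I}}|u^-(y)-u(y)|^2\leq4\Phi.
 \label{eq:energy}
\end{equation}

If \(D'\supset D\) consists of anchored grid points, then \(D'\) has the same
environment as \(D\), and \(u=Q_{D'}u^-\) on \(D'\). Expanding the square gives
\begin{equation}
 \sum_{y,y'\in D'}Q_{D'}(y,y')\,|u^-(y)-u^-(y')|^2
 =2\sum_{D'}u^-(u^--u)=2\Phi_D(A).
 \label{eq:trace}
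\end{equation}

In the next lemma, \(T\) is a deterministic set of grid points and \(D'=D\cup T\).
The words loose and anchored refer to \(D\). Part (a) is the pin test of
\cite{OpenAIOrder}.

\begin{lemma}
\label{lem:comparison}
\begin{enumerate}[label=(\alph*)]
\item If \(T\cap D=\emptyset\), then \(\PP_D(T\text{ is loose})\leq(2q)^{|T|}\), where
\[
 q:=\frac1{|T|}\sum_{y,y'\in T}\EE_{D'}Q_{D'}(y,y').
\]
\item If \(A\subset D'\) and \(0\leq a\leq\EE_{D'}\Phi_{D'}(A)\), then
\[
 \PP_D\bigl(T\text{ is anchored and }\Phi_{D'}(A)\leq a/4\bigr)\leq2e^{-a/8}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have \(n_{D'}\leq n_D\leq n_{D'}+|T|\) and \(Z_D\geq Z_{D'}\). Let \(\sigma\) be the
permutation of \(D'\). In (a), \(T\) is loose exactly when \(\sigma(T)=T\).
Lemma~\ref{lem:tools} and the arithmetic--geometric mean inequality give
\(\PP_{D'}(\sigma(T)=T)\leq q^{|T|}\), which proves the claim.

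If \(T\) is anchored, then \(n_D=n_{D'}\) and the two environments coincide. The
probability in (b) is therefore at most \(\PP_{D'}(\Phi_{D'}(A)\leq a/4)\). Put
\(Y=|\sigma(A)\setminus A|\). By the conditional Markov inequality, the last
probability is at most \(2\PP_{D'}(Y\leq a/2)\). Lemma~\ref{lem:tools}(b) and the
Chernoff bound finish the proof.
\end{proof}

\section{From flux estimates to a Poincar\'e inequality}
\label{sec:poincare}

We formulate the two estimates of the induction in Proposition~\ref{prop:induction}.
The rest of this section derives their consequences for the function \(u\). The
induction is closed in Section~\ref{sec:induction}.

Fix an integer \(b\geq2\) and constants \(a_*,c_*>0\). Let \(R\) be a power of two with
\begin{equation}
 \tfrac12(\log\beta)^5\leq\log R\leq\frac{c_*\beta}{\log\beta},
 \label{eq:R-range}
\end{equation}
and take \(L=bR^3\). Divide \(\T_L\) into \emph{boxes} of \(b\times b\) sites, each
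containing \(s:=rb^2\) slots. We index them by \(\Lambda=(\Z/R^3\Z)^2\), with the
sup-distance. The boxes of the sublattice \(R\Lambda\) are the \emph{reference boxes}.
The set \(D_0\) consists of all grid points above them. Put
\begin{equation}
 G:=\frac{\log R}{\pi r^2\beta},\qquad p:=3G,\qquad\lambda:=\log\frac1p,\qquad
 N:=\lceil\beta p^{-4}\rceil,\qquad M:=\lceil a_*\log\beta\rceil.
 \label{eq:scales}
\end{equation}
For large \(\beta\) we have \(1/\beta\leq p\leq c_*/\log\beta\),
\(\frac12\beta^{-4}\leq\kappa\leq p^4\), \(N\leq2\beta^5\) and \(Mp\leq2a_*c_*\). The
lower bound in \eqref{eq:R-range} gives \(\lambda^4/p=o(\beta)\).

Let \(\rho_0\in[\beta^7,2\beta^7)\) be a power of two and put \(\rho_i=2^i\rho_0\), as
long as \(\rho_i\leq R\). Let \(n\) be a power of four with
\(8\beta/s\leq n<32\beta/s\). A \emph{square of level \(i\)} is a set
\(K=z+[-\rho_i,\rho_i]^2\) with \(z\in\rho_i\Lambda\). Its \emph{cloud} consists of the
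\(n\) boxes
\[
 z+\frac{\rho_i}{\sqrt n}\,\{0,\ldots,\sqrt n-1\}^2,
\]
whose mutual distances exceed \(\beta^6\).

A \emph{pair of level \(i\geq1\)} consists of a square of level \(i\) and another square,
of level \(i\) or \(i-1\), that meets it. A family of such pairs is \emph{separated} if
distinct pairs are at distance at least \(20\rho_i\). A set \(A\subset D\) \emph{splits} a
pair if \(A\) contains all time-zero points of \(n/8\) boxes of one cloud, and
\(D\setminus A\) contains all time-zero points of \(n/8\) boxes of the other.

Consider the following properties of a pin set \(D\supset D_0\).
\begin{itemize}[leftmargin=3em]
\item[(L)] If \(T\) consists of \(k\leq M\) grid points at a common time, then
\(\PP_D(T\text{ is loose})\leq(kp)^k\).
\item[(F\(_i\))] If \(A\subset D\) splits \(k\) pairs of a separated family of level \(i\),
then \(\EE_D\Phi_D(A)\geq c_0\beta k\).
\end{itemize}

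\begin{proposition}
\label{prop:induction}
There are constants \(c_0,b,a_*,c_*\) such that, for large \(\beta\), every
\(D\supset D_0\) satisfies \textup{(L)} and all \textup{(F\(_i\))}. Moreover, for every
grid point \(y\),
\begin{equation}
 \PP_D(y\text{ is loose})\leq\bigl(2+o(1)\bigr)G.
 \label{eq:one-point}
\end{equation}
\end{proposition}

The constants \(c_0\) and \(a_*\) are absolute. They are determined in
Section~\ref{sec:induction} and in Proposition~\ref{prop:pairing}, respectively. We choose
\(b\) so that \(s\geq10^5/c_0\), and then choose \(c_*\) after \eqref{eq:closed}. For the
rest of this section, fix \(D\supset D_0\) and \(A\subset D\), and write \(u=u_A\) and
\(\Phi=\Phi_D(A)\).

\subsection{Microscopic estimates}

The time intervals \([\ell\kappa,(\ell+1)\kappa]\) are called \emph{layers}. A \emph{run} is
a set of consecutive layers, identified with the open interval that it covers. A
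\emph{cell} \((z,\ell)\) is a box during a layer. The cells form the graph
\(\Lambda\times\Z/N\Z\), with horizontal (spatial) and vertical (temporal) edges. A cell is
\emph{open} if all its slots are anchored throughout the layer, and \emph{closed}
otherwise. An edge is open if both its ends are.

For an open cell, let \(U(z,\ell)\) be the average of \(u\) over the cell. Summing over
edges within a run \(I\), or within the whole circle, we have
\begin{equation}
 r^2\kappa\sum_{e\text{ open, horizontal}}|\nabla_eU|^2\leq\cE(I),
 \qquad
 \kappa\sum_{e\text{ open}}|\nabla_eU|^2\leq C\cE(I).
 \label{eq:cell-energy}
\end{equation}
For the first bound, write the difference of two adjacent box averages as an average over
\(b^2\) straight paths of length \(b\), and apply Cauchy--Schwarz. Each lattice bond lies on
\(b\) such paths in total and carries \(r^2\) edges. For the second, the time derivative of a
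box average is bounded by the gradients on edges at that box. Its jumps are bounded by the
jumps at pins, and the site permutations do not change it. The same observations give
\begin{equation}
 \sum_{z:\,(z,0)\text{ open}}\ \sum_{y\text{ above }z\text{ at time }0}
 |u^-(y)-U(z,0)|^2\leq C\Phi/\kappa.
 \label{eq:ports}
\end{equation}

A cell is \emph{regular} if a horizontal path of open cells joins it to distance \(12M\).
Let \(\hU(z,\ell)\) be the value of \(U\) at a nearest regular cell in layer \(\ell\), or
zero if there is none. For a run \(J\), let \(\hU(z,J)\) be the average of \(\hU(z,\ell)\)
over \(\ell\in J\). A square is \emph{full} if at least half of the boxes in its cloud are
regular in layer zero.

Suppose that \(D\) satisfies (L). For any given \(k\leq2M\) boxes,
\begin{equation}
 \PP_D(\text{each is closed in layer }\ell\text{ or }\ell+1)\leq\bigl(C\sqrt{kp}\bigr)^k.
 \label{eq:closed}
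\end{equation}
Indeed, each such box has a loose slot at time \(\ell\kappa\), or is touched by a link
during the two layers. If at least half are of the first kind, apply (L) to one slot in
each of \(\lceil k/2\rceil\) boxes. Otherwise at least \(k/4\) pairwise nonadjacent boxes are
touched by links. By Lemma~\ref{lem:tools}(c), this has probability at most
\(C^k\kappa^{k/4}\). We choose \(c_*\) so that \(C\sqrt{2Mp}\leq10^{-4}\) in
\eqref{eq:closed}.

\begin{lemma}
\label{lem:geometry}
Assume \textup{(L)}.
\begin{enumerate}[label=(\alph*)]
\item Each edge \(e\) of the cell graph has a random radius
\(d_e\in\{1,\ldots,M,\infty\}\) with
\[
 \PP_D(d_e>d)\leq C\sqrt p\,e^{-d}\qquad(1\leq d\leq M).
\]
If \(d_e<\infty\), the regular cells that define \(\hU\) at the ends of \(e\) are joined by
an open path that lies in the layers of \(e\), within distance \(6d_e\) of \(e\). If
\(d_e=1\), both ends of \(e\) are regular.
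\item A given square is full with probability at least \(1-\beta^2e^{-M}\).
\item A given cell above a reference box is regular with probability \(1-o(p)\).
\end{enumerate}
\end{lemma}

\begin{proof}
A \(*\)-path is a self-avoiding path in \(\Lambda\) with steps of sup-length one. At most
\(8^k\) such paths with \(k\) boxes start at a given box.

(a) Let \(z\) be the box of one end of \(e\). Call a box blocked if it is closed in a layer
of \(e\). Let \(d_e\) be the least \(d\leq M\) such that, for every \(k\in[d,M]\), no blocked
\(*\)-path of \(k\) boxes starts within distance \(20k\) of \(z\). Put \(d_e=\infty\) if there
is no such \(d\). The tail bound follows from \eqref{eq:closed}.

Let \(d=d_e<\infty\). Suppose that a blocked \(*\)-circuit surrounds the square of radius
\(2d\) about \(z\), and that its largest distance from \(z\) is \(\rho\leq20M\). It then
contains a forbidden path with \(k=\max\{d,\lceil\rho/20\rceil\}\). Hence, by planar duality,
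an unblocked path runs from distance \(2d+1\) to distance \(20M\). Its first box is regular in
the layers of \(e\). The two regular cells in question therefore lie within distance \(5d\) of
\(z\). Similarly, an unblocked circuit surrounds \(z\) at distances in \((5d,6d]\). The open
paths issuing from the two regular cells meet this circuit, which gives the required
connection. If \(d=1\), all boxes within distance \(20\) are unblocked, so the ends of \(e\)
are joined to the long path.

(b) An irregular cell is closed, or is surrounded by a closed \(*\)-circuit within distance
\(12M\). The probability that a closed \(*\)-path of \(M\) cells starts within \(12M\) of the
cloud is at most \(CnM^2e^{-M}\). Outside this event, each irregular cell of the cloud has a
closed \(*\)-path of some length \(k<M\) starting within distance \(k\). Paths that belong to
different cells of the cloud are disjoint.

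Fix \(M\) cells of the cloud and suppose that all are irregular. Collect their paths in order,
until the total length \(k'\) reaches \(M\). Then \(k'<2M\), and there are at most
\((2\cdot9\cdot8)^{k'}\) possible collections. By \eqref{eq:closed}, the probability is at most
\(2(0.0144)^M\). Markov's inequality for the number of irregular \(M\)-subsets costs the factor
\(\binom nM/\binom{n/2}M\leq3^M\). This proves (b).

(c) A reference box is anchored at all grid times, so its cell is closed with probability
\(O(\kappa)\). A surrounding \(*\)-circuit has at least four cells. By \eqref{eq:closed}, a
closed one occurs with probability \(O(p^2+M^2e^{-M})\).
\end{proof}

We next compare \(\hU\) with the value of \(u\) seen by a walk. Let
\(\tau_*\in[\lambda^2/p,2\lambda^2/p]\) be a multiple of \(\kappa\). A \emph{window} is a run
of duration \(\tau_*\). Let \(y\) be a pin above the box \(z\). Denote by \(\nu^y_\tau\) the law
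at time \(\tau\) of the forward or backward walk from \(y\), not stopped at pins. Let \(J\) be a
window that lies within time \(\lceil\lambda^2\rceil\tau_*\) after or before \(y\),
respectively. Write \(\cE(z,J)\) for the part of \(\cE(J)\) within distance \(\beta^2\) of \(z\).

\begin{lemma}
\label{lem:walk}
Assume \textup{(L)}. Then
\begin{equation}
 \Bigl|\frac1{\tau_*}\int_J\langle\nu^y_\tau,u_\tau\rangle\,d\tau-\hU(z,J)\Bigr|
 \leq C\Bigl(\frac p\lambda\,\cE(z,J)\Bigr)^{1/2}+\Delta,
 \qquad\EE_D\Delta=o(p).
\end{equation}
\end{lemma}

\begin{proof}
Each jump of the walk between sites uses a link of the loop configuration or one of its own
clocks. By Lemma~\ref{lem:tools}(c), the mean number of time-ordered paths from \(y\) with \(k\)
such jumps in a time \(t<\beta\) is at most \((Ct)^k/k!\). Take \(\varrho=C\lambda^4/p\) with
\(C\) large. The annealed probability that the walk moves more than \(\varrho\) sites in the
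relevant time is then \(o(p)\).

Call a layer tame if it has a regular cell within distance \(7M\) of \(z\) and if, within
\(2\varrho\) sites of \(y\), there is no link and no \(*\)-connected set of four sites that each
carry a loose slot. By (L) and Lemma~\ref{lem:geometry}(a), a layer fails to be tame with
probability at most
\[
 C\varrho^2(\kappa+p^4)+Ce^{-M}=o(p).
\]

In a tame layer, the nearby sites with a loose slot form \(*\)-clusters of at most three sites.
Such a cluster encloses no site. It is surrounded by a connected ring of fully anchored sites,
and each of its sites has a neighbour in that ring. Rerouting along these rings shows that any
two anchored slots within \(\varrho\) sites of \(y\) have effective resistance at most
\(C\log\varrho\leq C\lambda\), using only edges within \(2\varrho\) sites. The squared
oscillation of \(u_\tau\) over these slots is thus at most \(C\lambda\) times the local part of
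\(\|\nabla u_\tau\|^2\). The cell that defines \(\hU(z,\ell)\) lies in this region, since
\(M=o(\varrho)\). Average over \(J\) and use \(\lambda/\tau_*\leq p/\lambda\). Since
\(0\leq u\leq1\), the other layers and the escaped mass contribute \(\Delta\).
\end{proof}

\subsection{Control at all scales}

For a full square \(K\), let \(\mu(K)\) be a median of \(U(z,0)\) over the regular cells of its
cloud, chosen among the attained values. At least \(n/4\) of these values are at least
\(\mu(K)\), and at least \(n/4\) are at most \(\mu(K)\). Put \(\mu(K)=0\) if \(K\) is not full.

\begin{lemma}
\label{lem:poincare}
Assume that \textup{(F\(_i\))} holds for every pin set containing \(D\). With
\(\PP_D\)-probability at least \(1-e^{-c\beta}\),
\begin{equation}
 \sum_{(K,K')}|\mu(K)-\mu(K')|^2\leq\beta^6\Phi,
 \label{eq:poincare}
\end{equation}
where the sum runs over all pairs of level \(i\) whose two squares are full.
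\end{lemma}

\begin{proof}
Consider the following deterministic data:
\begin{itemize}
\item a separated family of \(k\geq1\) pairs of level \(i\);
\item the set \(T\) of time-zero points above some of the boxes in their clouds;
\item a set \(A'\subset D\cup T\) that splits at least \(k/8\) of the pairs. On \(T\), it is a
union of whole boxes. Outside \(T\), it agrees with one of \(\emptyset\), \(A\),
\(D\setminus A\) and \(D\).
\end{itemize}
By (F\(_i\)) and Lemma~\ref{lem:comparison}(b),
\[
 \PP_D\bigl(T\text{ is anchored and }\Phi_{D\cup T}(A')\leq c_0\beta k/32\bigr)
 \leq2e^{-c_0\beta k/64}.
\]
For each \(k\) there are at most \(4(CR^6\,3^{2n})^k\leq e^{c_0\beta k/128}\) choices of the
data. Here we used \(\log R=o(\beta)\), \(n<32\beta/s\) and the choice of \(s\). Hence, with
probability at least \(1-e^{-c\beta}\),
\begin{equation}
 \Phi_{D\cup T}(A')\geq c_0\beta k/32
 \quad\text{for all such data with \(T\) anchored.}
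 \label{eq:all-cuts}
\end{equation}
We work on this event.

Let \(0<\varepsilon\leq1\). Take a separated family of \(k\) pairs of full squares whose medians
differ by at least \(\varepsilon\). In each pair, select \(n/4\) regular boxes from the cloud with
the larger median, with values at least that median. Likewise select \(n/4\) from the other cloud,
with values at most the smaller median. Let \(T\) be the set of their time-zero points. It is
anchored, and \(|T|\leq16\beta k\).

Define \(V\) on \(D'=D\cup T\) by \(V=U(z,0)\) above a selected box \(z\) at time zero, and by
\(V=\1_A\) on \(D\setminus T\). By \eqref{eq:trace} and \eqref{eq:ports},
\[
 X:=\sum_{y,y'\in D'}Q_{D'}(y,y')\,|V(y)-V(y')|^2\leq C\Phi/\kappa.
\]

Cut \(\R\) into half-open intervals of length \(\varepsilon\), with a uniformly random shift.
Colour each interval black or white by an independent fair coin. Let \(A'\) be the set of points
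at which \(V\) is black. In each pair, the high and the low values lie in different intervals.
With probability at least \(1/4\), half of the high values are black and half of the low values
are white, so the pair is split. Consequently at least \(k/8\) pairs are split with probability at
least \(1/7\). Two values at distance \(t\) receive different colours with probability at most
\(\min\{t/\varepsilon,1\}\). Averaging \eqref{eq:all-cuts} over the colouring therefore gives
\[
 \frac{c_0\beta k}{224}
 \leq\sum_{y,y'}Q_{D'}(y,y')\min\Bigl\{\frac{|V(y)-V(y')|}\varepsilon,1\Bigr\}
 \leq X+\frac{(2|T|X)^{1/2}}\varepsilon.
\]
In the last step, the terms with \(y,y'\notin T\) have \(|V(y)-V(y')|\in\{0,1\}\). The other
terms have total weight at most \(2|T|\) and are bounded by Cauchy--Schwarz. It follows that
\(k\varepsilon^2\leq C\Phi/\kappa\).

Every family of pairs contains a separated subfamily of proportional size. The \(k\)-th largest
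term in \eqref{eq:poincare} is thus at most \(C\Phi/(\kappa k)\). The sum is at most
\(C\kappa^{-1}\Phi\log R\leq\beta^6\Phi\).
\end{proof}

We now combine the scales. Let \(\theta\) be a deterministic flow on the cell graph. Denote its
horizontal and vertical parts by \(\theta_{\rm h}\) and \(\theta_{\rm v}\), and its divergence by
\(\varphi\). Norms without a subscript are \(\ell^2\)-norms. Assume that \(\theta\) is supported
in a run \(I\), above a set covered by \(k\) squares of level \(j\geq1\).

\begin{proposition}
\label{prop:pairing}
Assume \textup{(L)} for \(D\), and \textup{(F\(_i\))} for all \(i<j\) and all pin sets containing
\(D\). Then
\begin{equation}
\begin{split}
 \EE_D|\langle\varphi,\hU\rangle|
 \leq{}&\Bigl(\frac{1+o(1)}r\|\theta_{\rm h}\|+C\|\theta_{\rm v}\|\Bigr)
 \Bigl(\frac{\EE_D\cE(I)}\kappa\Bigr)^{1/2}\\
 &+\beta^{-10}\Bigl(\|\varphi\|_1+\|\theta\|\,(\EE_D\Phi+k)^{1/2}\Bigr).
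\end{split}
\label{eq:pairing}
\end{equation}
\end{proposition}

\begin{proof}
In this proof, \(\alpha\) denotes absolute exponents that do not depend on \(a_*\). Let
\(\psi_K\) be the bilinear tent function of the square \(K\). At each level these functions form a
partition of unity. Put \(W_i=\sum_K\psi_K\mu(K)\), where the sum runs over level \(i\).

A square of level \(i\geq1\) is good if all squares of levels \(i\) and \(i-1\) that meet it are
full. A square of level zero is good if all squares of level zero that meet it are full and, in
all layers, \(d_e<\infty\) for every edge within distance \(4\rho_0\) of its centre. Let \(g_i\) be
the sum of \(\psi_K\) over the good squares of level \(i\). Define \(\tU\) by truncating
\begin{equation}
 W_{j-1}+\sum_{i=1}^{j-1}g_i\,(W_{i-1}-W_i)+g_0\,(\hU-W_0)
 \label{eq:interpolation}
\end{equation}
to \([0,1]\). Call an edge sound if \(g_0=\cdots=g_{j-1}=1\) at both its ends. There the sum
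telescopes, so \(\tU=\hU\), and \(d_e<\infty\). There are fewer than \(\beta\) levels. By
Lemma~\ref{lem:geometry}, a given edge is therefore unsound with probability at most
\(\beta^\alpha e^{-M}\).

We bound the Dirichlet energy of \eqref{eq:interpolation} on the support of \(\theta\). Since
\(|\nabla W_{j-1}|\leq C/\rho_j\), the first term contributes at most \(CNk\). On a good square
\(K\) of level \(i\), the function \(\psi_K(W_{i-1}-W_i)\) has gradient at most
\(C\rho_i^{-1}\max_{K'}|\mu(K)-\mu(K')|\), where \((K,K')\) ranges over pairs. By
Lemma~\ref{lem:poincare}, the \(i\)-th term has energy at most \(CN\beta^6\Phi\). Near a good square
of level zero, all the medians that enter \(W_0\) are values of \(\hU\). By
Lemma~\ref{lem:geometry}(a), any two nearby values of \(\hU\) are values of \(U\) at cells joined by
a nearby open path of length at most \(\beta^\alpha\). By \eqref{eq:cell-energy}, the last term has
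energy at most \(\beta^\alpha\Phi\). Thus, outside an event of probability \(\beta e^{-c\beta}\),
\[
 \sum_{e\in\operatorname{supp}\theta}|\nabla_e\tU|^2\leq\beta^\alpha(\Phi+k).
\]

Discarding this event and replacing \(\hU\) by \(\tU\) costs at most
\((\beta e^{-c\beta}+\beta^\alpha e^{-M})\|\varphi\|_1\) in expectation. We then use
\(|\langle\varphi,\tU\rangle|\leq\sum_e|\theta_e||\nabla_e\tU|\). By Cauchy--Schwarz, the unsound
edges contribute at most \(\beta^\alpha e^{-M/2}\|\theta\|(\EE_D\Phi+k)^{1/2}\). For a sufficiently
large absolute \(a_*\), these errors are bounded by the second line of \eqref{eq:pairing}.

A sound horizontal edge with \(d_e=1\) is open and has \(\nabla_e\tU=\nabla_eU\). For every other
sound edge, use the path in Lemma~\ref{lem:geometry}(a). The sound edges then contribute at most
\[
 \sum_{e\text{ open, horizontal}}|\theta_e||\nabla_eU|
 +\sum_{e'\text{ open}}\Theta_{e'}|\nabla_{e'}U|.
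\]
Here \(\Theta_{e'}\) is the sum of \(|\theta_e|\) over the other sound edges \(e\) whose path
contains \(e'\). It is supported in \(I\). Decompose this sum according to the displacement from
\(e\) to \(e'\). Minkowski's inequality and the tail bound on \(d_e\) give
\[
 \bigl(\EE_D\|\Theta\|^2\bigr)^{1/2}\leq Cp^{1/4}\|\theta_{\rm h}\|+C\|\theta_{\rm v}\|.
\]
Cauchy--Schwarz and \eqref{eq:cell-energy} yield the first line of \eqref{eq:pairing}.
\end{proof}

\section{Induction on the pin set}
\label{sec:induction}

We prove Proposition~\ref{prop:induction} by applying Proposition~\ref{prop:pairing} to two
explicit flows. The first gives the return probability with its exact constant. The second gives
the flux between clouds.

Both are built from the same two pieces. Let \(J\) be a window contained in a run \(I\), and let
\(|J|=\tau_*/\kappa\) and \(|I|\) be their numbers of layers. In a three-dimensional cube of side
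\(|I|\), the free-boundary Green function is \(O(1/(1+\text{distance}))\). There is therefore a unit
flow from the uniform measure on \(\{z\}\times J\) to the uniform measure on \(\{z\}\times I\),
supported in \(I\) within distance \(N\) of \(z\), with
\begin{equation}
 \|\theta\|^2\leq C\frac{\log|J|}{|J|}\leq C\frac{\kappa p}\lambda.
 \label{eq:local-flow}
\end{equation}
We call it the local flow at \(z\). Second, a flow on \(\Lambda\) can be divided equally among the
layers of \(I\). The result is horizontal, and its squared norm is that of the planar flow divided
by \(|I|\).

\begin{proof}[Proof of Proposition~\ref{prop:induction}]
We use downward induction on \(D\) in the finite set of grid points. Assume that (L) and all
(F\(_i\)) hold for every pin set strictly containing \(D\). We first prove (L) for \(D\), and then
(F\(_j\)) by induction on \(j\). All error terms are uniform in \(D\), so a single lower bound on
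\(\beta\) serves for every step.

\medskip\noindent\emph{Proof of \textup{(L)} and \eqref{eq:one-point}.}
Let \(T\) consist of \(1\leq k\leq M\) grid points at time \(t_0\). If \(T\) meets \(D\), the
probability is zero. This covers the initial case, in which every grid point is pinned. Otherwise put
\(D'=D\cup T\) and \(u=u_T\), defined with the pins \(D'\). All results of
Section~\ref{sec:poincare} apply to \(D'\), and \(\Phi\leq k\). Until the end of this part,
expectations refer to \(\PP_{D'}\).

Let \(J\subset I\subset(t_0,t_0+\beta)\), where \(J\) is a window and the run \(I\) has duration
\((1-o(1))\beta\). We claim that, for every box \(z\),
\begin{equation}
 \EE_{D'}\hU(z,J)\leq\bigl(1+o(1)\bigr)\Bigl(\frac G2\,\EE_{D'}\cE(I)\Bigr)^{1/2}+o(p).
 \label{eq:column}
\end{equation}
Take a square with \(z\) near its centre that consists of \(\lceil\beta\rceil^2\) tiles of side
\(R\). The electrical flow from \(z\) to the uniform measure on this square has squared norm
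\((2\pi)^{-1}\log(\beta R)+O(1)\). Gathering the mass of each tile at its reference box requires a
flow of squared norm \(O(\beta^{-2}\log R)\). Divide the sum of these flows among the layers of
\(I\), and add the local flow at \(z\). By \eqref{eq:scales} and \eqref{eq:local-flow}, the
resulting flow satisfies
\[
 \frac{\|\theta_{\rm h}\|^2}{r^2\kappa}\leq\bigl(1+o(1)\bigr)\frac{\log R}{2\pi r^2\beta}
 =\bigl(1+o(1)\bigr)\frac G2,
 \qquad\frac{\|\theta_{\rm v}\|^2}\kappa=o(G).
\]
It is covered by \(O(\beta^2)\) squares of the top level, so the second line of \eqref{eq:pairing}
is \(o(p)\). Above a reference box, \(u^-\) vanishes at every grid time. Hence \(U\leq C\kappa\) on
its open cells, and \(\EE_{D'}\hU=o(p)\) there by Lemma~\ref{lem:geometry}(c).
Proposition~\ref{prop:pairing} now gives \eqref{eq:column}.

We next bound the energy. For \(t_0<\tau\leq t_0+\beta\), put
\[
 e(\tau):=\|u_\tau^-\|^2-\|u_{t_0}\|^2.
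\]
At all pins strictly between \(t_0\) and \(t_0+\beta\) we have \(u^-=0\). Therefore \(e\) is
nondecreasing and \(e(\tau)\geq\cE((t_0,\tau))\). Also \(e(t_0+\beta)\leq k\).

Write \(u_\tau=v_\tau+w_\tau\), where \(v_\tau\) is the probability that the next pin is a point of
\(T\), reached at time \(t_0+\beta\). Then \(v_\tau\leq\sum_{y\in T}\nu^y_\tau\) for the backward
walks started at time \(t_0+\beta\). The function \(w_\tau\) is the image of \(u_{t_0}\) under a
doubly substochastic matrix, so \(\|w_\tau\|\leq\|u_{t_0}\|\). Thus, for almost every \(\tau\),
\begin{equation}
 e(\tau)\leq\|v_\tau\|^2+2\langle v_\tau,w_\tau\rangle
 \leq2\sum_{y\in T}\langle\nu^y_\tau,u_\tau\rangle.
 \label{eq:energy-split}
\end{equation}

Let \(\omega=\lceil\lambda^2\rceil\). For \(0\leq i\leq\omega\), put
\[
 \tau_i:=t_0+\beta-(\omega-i)\tau_*,\qquad X_i:=\EE_{D'}e(\tau_i)+k^2p^2.
\]
Since \(X_\omega/X_0\leq2p^{-2}\), there is an \(i\geq1\) with
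\(X_i\leq(2p^{-2})^{1/\omega}X_{i-1}=(1+o(1))X_{i-1}\). Take \(I=(t_0,\tau_i)\). Its duration is
\((1-o(1))\beta\), because \(\omega\tau_*=O(\lambda^4/p)=o(\beta)\). Average
\eqref{eq:energy-split} over the window \((\tau_{i-1},\tau_i)\), and apply Lemma~\ref{lem:walk} and
\eqref{eq:column}. This gives
\[
 X_{i-1}\leq2k\bigl(1+o(1)\bigr)\bigl(GX_i/2\bigr)^{1/2}+o(k^2p),
\]
and hence \(X_i\leq(2+o(1))k^2G\).

Finally, let \(y\in T\). For the forward walk, \(u(y)\leq\langle\nu^y_\tau,u_\tau\rangle\) when
\(t_0<\tau<t_0+\beta\), since every pin met in between has \(u^-=0\). Apply Lemma~\ref{lem:walk} and
\eqref{eq:column} with the window \((t_0,t_0+\tau_*)\) and the same \(I\). We obtain
\[
 \EE_{D'}u(y)\leq\bigl(1+o(1)\bigr)\bigl(GX_i/2\bigr)^{1/2}+o(p)\leq\bigl(1+o(1)\bigr)kG.
\]
Lemma~\ref{lem:comparison}(a) gives \(\PP_D(T\text{ is loose})\leq((2+o(1))kG)^k\). Since
\(p=3G\), this proves (L) and \eqref{eq:one-point}.

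\medskip\noindent\emph{Proof of \textup{(F\(_j\))}.}
Assume also (F\(_i\)) for \(D\) and all \(i<j\). Then Proposition~\ref{prop:pairing} applies to
\(D\) at level \(j\). Let \(A\) split \(k\) separated pairs of level \(j\), and put \(u=u_A\). From
each pair, take \(n/8\) boxes whose time-zero points lie in \(A\), and \(n/8\) whose time-zero points
lie in \(D\setminus A\), as in the definition of splitting. Call the two resulting sets of boxes
\(B_+\) and \(B_-\). With \(J=(0,\tau_*)\) and \(I=(0,\beta)\), define \(\varphi\) by
\[
 \langle\varphi,\hU\rangle
 =\frac8n\Bigl(\sum_{z\in B_+}\hU(z,J)-\sum_{z\in B_-}\hU(z,J)\Bigr).
\]
Put \(x:=\EE_D\Phi/(\beta k)\).

For the forward walk, \(\langle\nu^y_\tau,u_\tau\rangle\) changes with \(\tau\) only through the
jumps of \(u\) at pins. The sum of \(\nu^y_\tau\) over time-zero points \(y\) is at most one. By
\eqref{eq:jumps},
\[
 \sum_{y\in D\text{ at time }0}\bigl|\1_A(y)-\langle\nu^y_\tau,u_\tau\rangle\bigr|\leq2\Phi
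 \qquad(0<\tau<\beta).
\]
The neighbourhoods that define \(\cE(z,J)\), for \(z\in B_+\cup B_-\), have bounded overlap.
Lemma~\ref{lem:walk}, Cauchy--Schwarz and \(sn\geq8\beta\) now give
\begin{equation}
\begin{split}
 \EE_D\langle\varphi,\hU\rangle
 &\geq k-\frac{16\,\EE_D\Phi}{sn}-C\Bigl(\frac{kp\,\EE_D\Phi}{n\lambda}\Bigr)^{1/2}-o(k)\\
 &\geq k\bigl(1-2x-o(1)\sqrt x-o(1)\bigr).
\end{split}
\label{eq:flux-lower}
\end{equation}

To construct a flow with divergence \(\varphi\), begin with the local flows at the boxes of
\(B_\pm\), weighted by \(\pm8/n\). They have bounded overlap, so their sum has squared norm at most
\(Ck\kappa p/(n\lambda)=o(\kappa k/\beta)\). In the plane, spread the mass of each chosen box over its
tile in the grid of the cloud. This costs \(O(\log R/n)=o(1)\) per pair. The two measures obtained in
a pair have densities at most an absolute constant times \(\rho_j^{-2}\), in a common square of side
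\(8\rho_j\). By the Poincar\'e inequality on that square, they are joined by a flow whose squared norm
is at most an absolute constant. These squares are disjoint for different pairs. After dividing the
planar flow among the \(N\) layers, we obtain
\[
 \|\theta_{\rm h}\|^2\leq C_1\frac{\kappa k}\beta,\qquad
 \|\theta_{\rm v}\|^2=o\Bigl(\frac{\kappa k}\beta\Bigr),
\]
with \(C_1\) absolute. Proposition~\ref{prop:pairing}, \eqref{eq:energy} and \eqref{eq:flux-lower}
yield
\[
 1\leq2x+\bigl(2\sqrt{C_1}+o(1)\bigr)\sqrt x+o(1).
\]
For large \(\beta\), this implies \(x\geq c_0:=\min\{1/8,1/(64C_1)\}\). The constant \(c_0\) is
absolute, as was required for the choice of \(b\). This completes the induction.
\end{proof}

\section{Magnetization and susceptibility}
\label{sec:thermodynamics}

The reference pins are so sparse that they change the free energy by much less than the field does.
The estimate \eqref{eq:one-point} therefore bounds the magnon density from above. The matching lower
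bound comes from Bogoliubov's inequality, as in \cite{MerminWagner}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take \(c_S=c_*\), and let \(h\) satisfy \eqref{eq:range}. Choose a power of two \(R\) with
\(\beta^6/h\leq R^2<4\beta^6/h\). Then \eqref{eq:R-range} holds for large \(\beta\), and
\[
 rG=\bigl(1+o(1)\bigr)\frac{\log(1/h)}{4\pi S\beta}.
\]
In \eqref{eq:toth}, bound the factor of an anchored loop below by \(1\), and that of a loose loop by
\(2e^{-\beta h|\gamma|/2}\). Jensen's inequality and \eqref{eq:one-point} give
\[
 \Tr e^{-\beta H_{L,h}}\geq Z_{D_0}\exp\bigl(-(1+o(1))\,\beta h\,rGL^2\bigr).
\]
On the other hand, \(\Tr e^{-\beta H_{L,0}}\leq2^{|D_0|}Z_{D_0}\), and \(|D_0|=rNL^2/R^2\). Changing
boundary bonds shows that the free energy per site of \(\T_L\) differs from \(f\) by at most \(C/L\).
Thus
\begin{equation}
 f(\beta,h)-f(\beta,0)\leq\bigl(1+o(1)\bigr)rGh+\frac{rN}{\beta R^2}+\frac CL
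 =\bigl(1+o(1)\bigr)rGh.
 \label{eq:increment}
\end{equation}
Since \(f\) is concave in \(h\), the derivative \(S-m=\partial_hf\) is at most the left side of
\eqref{eq:increment} divided by \(h\). This proves the upper bound in \eqref{eq:main}.

For the lower bound, let \(L\) be arbitrary and put
\[
 a_k:=\frac1L\sum_xe^{ik\cdot x}S_x^-,\qquad m_L:=\langle S_0^3\rangle_{L,h},\qquad
 \varepsilon(k):=2\sum_{\nu=1}^2(1-\cos k_\nu).
\]
Then \(\langle[a_k^*,a_k]\rangle=2m_L\). With \(x,y\) any two neighbouring sites,
\[
 \langle[a_k^*,[H_{L,h},a_k]]\rangle
 =2hm_L+\varepsilon(k)\,\langle\Sp_x\cdot\Sp_y+S_x^3S_y^3\rangle\leq2S\bigl(h+S|k|^2\bigr).
\]
Bogoliubov's inequality gives
\[
 \langle a_ka_k^*\rangle\geq\frac{2m_L^2}{\beta S(h+S|k|^2)}-S.
\]
The left side is nonnegative. Its average over \(k\) is
\(\langle S_0^-S_0^+\rangle\leq2S(S-m_L)\). Keep only the modes with \(|k|^2\leq1/\beta\) and let
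\(L\to\infty\). For every \(h>0\) we obtain
\begin{equation}
 S-m\geq\frac{m^2}{S^2}\,\frac{\log(1+S/(\beta h))}{4\pi S\beta}-\frac1{8\pi\beta}.
 \label{eq:bogoliubov}
\end{equation}
In the range \eqref{eq:range}, the upper bound shows that \(m\to S\). Hence \eqref{eq:bogoliubov}
gives the lower bound in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:susceptibility}]
Let \(S^3_{\rm tot}=\sum_xS_x^3\). The function \(t\mapsto\langle e^{tS^3_{\rm tot}}\rangle_{L,0}\)
is even and entire of exponential type. By the Lee--Yang theorem \cite{Asano,SuzukiFisher}, its zeros
are imaginary. It is therefore a product of factors \(1+t^2/t_j^2\) with \(t_j>0\). As in
\cite{Newman}, this implies
\[
 \log\bigl\langle e^{\beta hS^3_{\rm tot}}\bigr\rangle_{L,0}
 \leq\frac{\beta^2h^2}2\bigl\langle(S^3_{\rm tot})^2\bigr\rangle_{L,0}.
\]
Divide by \(\beta L^2\) and let \(L\to\infty\) to get
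\[
 hS-\bigl(f(\beta,h)-f(\beta,0)\bigr)\leq\frac{h^2}2\chi(\beta).
\]
Take \(h=\exp(-c_S\beta/\log\beta)\). By \eqref{eq:increment}, the left side is at least \(hS/2\) for
large \(\beta\). Hence \(\chi\geq S/h\), which is \eqref{eq:chi}.

At the same field, Theorem~\ref{thm:main} gives \(m\geq S/2\). This is the lower bound in
\eqref{eq:crossover}. Conversely, if \(m(\beta,h)\geq S/2\), then \eqref{eq:bogoliubov} implies
\(\log(1+S/(\beta h))\leq8\pi S^2\beta+2S\). This proves the upper bound.
\end{proof}

\end{document}
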